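# Existence and uniqueness of Guderley's converging–diverging shock for every adiabatic exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jenssen and Tsikkou proved that Guderley's similarity flow is a weak solution of the Euler system, assuming that it exists and has several numerically observed properties. We remove these assumptions for every $\gamma>1$, in cylindrical and spherical symmetry. We also prove that exactly one similarity exponent admits a monotone converging profile, that no smaller exponent admits any converging profile, and that the self-similar continuation past collapse is unique with no condition at the centre. Existence was previously known for $\gamma\le3$, and uniqueness, in narrower classes, for $\gamma$ up to about $1.7$. The proofs use no computer assistance.

## 1. Introduction

Let $n\in\{2,3\}$ and $\gamma>1$. Consider the Euler system on $\mathbb R\times\mathbb R^n$:
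$$
\rho_t+\operatorname{div}(\rho\mathbf u)=0,\quad (\rho\mathbf u)_t+\operatorname{div}(\rho\mathbf u\otimes\mathbf u)+\nabla p=0,\quad \mathcal E_t+\operatorname{div}((\mathcal E+p)\mathbf u)=0, \tag{1.1}
$$
where $\mathcal E=\frac12\rho|\mathbf u|^2+\frac p{\gamma-1}$. With $c^2=\gamma p/\rho$, a radial similarity flow of exponent $\lambda>1$ has the form
$$
x=\frac t{r^\lambda},\qquad u=-\frac r{\lambda t}V(x),\qquad c=-\frac r{\lambda t}C(x),\qquad \rho=R(x).
$$
Put $W=1+V$ and $s=-\lambda^{-1}\log|x|$. A dot denotes $d/ds$. Then (1.1) becomes
$$
\begin{gathered}
W\dot R/R+\dot V+nV=0,\qquad W\dot C/C+\tfrac{\gamma-1}2(\dot V+nV)+\lambda+V=0,\\
W\dot V+V(\lambda+V)+\gamma^{-1}C^2T=0,\qquad T:=2+\dot R/R+2\dot C/C=r\partial_r\log p .
\end{gathered}\tag{1.2}
$$
In Guderley's problem [G], $(V,C,R)=(0,0,1)$ for $x<-1$, and there is a shock at $x=-1$. The state behind it is
$$
(V,C,R)(-1)=\Big(-\frac2{\gamma+1},\ \frac{\sqrt{2\gamma(\gamma-1)}}{\gamma+1},\ \frac{\gamma+1}{\gamma-1}\Big). \tag{1.3}
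$$

A **converging profile** is a $C^1$ solution of (1.2)–(1.3) on $[-1,0)$ with $C,R>0$ and $(V,C)\to(0,0)$ as $x\uparrow0$. It is **monotone** if $V$ is nondecreasing.

A **continuation** of such a profile is a triple $(V,C,R)$ on $(0,\infty)$ with the following properties.

- Off a finite set it is $C^1$ and solves (1.2), with the same $\lambda$.
- At every $x>0$ it has finite one-sided limits, with $C<0<R$.
- Its jumps satisfy the Rankine–Hugoniot and entropy conditions.
- The limits of $(V/x,C/x,R)$ as $x\downarrow0$ equal those of the converging profile as $x\uparrow0$.

Nothing is required as $x\to\infty$, which corresponds to the centre $r=0$.

### Previous results

The main theorem of Jenssen and Tsikkou [JT] states that a converging–diverging flow of this kind is a weak solution of (1.1), provided $1<\lambda<1+n/2$ and:

- **(P1)** $1+V$ is bounded above and below by positive constants;
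- **(P2)** $\ell=\lim_{x\to0}V/x$ and $L=\lim_{x\to0}C/x$ satisfy $-\infty<L<0<\ell<\infty$;
- **(P3)** $(V,C)\to\big(-\frac{2(\lambda-1)}{n\gamma},-\infty\big)$ as $x\to\infty$.

For the existence of the flow and for these hypotheses, [JT] relies on the numerical work of Lazarus [L].

The best rigorous constructions are due to Jang, Liu and Schrecker. For $1<\gamma\le3$ they construct an analytic monotone converging profile [JLS1] and a reflected shock [JLS2]. For $\gamma$ below a threshold $\gamma_\star\in(5/3,1.71)$, they prove that the exponent is unique among analytic monotone profiles. In the same range they prove uniqueness of the continuation among single-shock flows satisfying (P3). That the other possible jumps give no global flow is argued heuristically in [JT] and stated as an expectation in [JLS2].

Later work treats formation of the Guderley shock from shock-free data [CSV]. Radial stability, allowing a small counter-pressure, is proved in [C] for $n=3$ and $\gamma\le5/3$.

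### The result

**Theorem.** *Let $n\in\{2,3\}$ and let $\gamma>1$ be arbitrary.*

**(a)** *There is exactly one $\lambda_*>1$ for which a monotone converging profile exists. It satisfies $\lambda_*<(n+1)/2$ and is real-analytic in $\gamma$. The profile is analytic on $[-1,0]$ and satisfies (P2).*

**(b)** *For $1<\lambda<\lambda_*$ there is no converging profile, monotone or not. For $\lambda=\lambda_*$ there is only one.*

**(c)** *This profile has exactly one continuation. The continuation has a single shock, of positive strength, and is analytic elsewhere. Properties (P1) and (P3) hold.*

**(d)** *The resulting unbounded flow is a weak solution of (1.1) on $\mathbb R\times\mathbb R^n$. Its fluxes are locally integrable, and $\rho,\rho\mathbf u,\mathcal E\in C(\mathbb R;L^1_{\rm loc})$. For every bounded nondecreasing $\chi\in C^1[0,\infty)$,*
$$
\partial_t\big(\rho\,\chi(p\rho^{-\gamma})\big)+\operatorname{div}\big(\rho\mathbf u\,\chi(p\rho^{-\gamma})\big)\ge0\quad\text{in distributions.}
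$$

Thus the conclusion of [JT] holds unconditionally for every $\gamma>1$. Existence is new for $\gamma>3$. Uniqueness of the exponent and of the reflected shock is new for $\gamma>\gamma_\star$. To our knowledge, (b) and uniqueness without assuming (P3) are new for every $\gamma$.

Some selection rule in (a) is expected to be necessary, since Lazarus numerically found families of non-analytic profiles. All our uniqueness statements concern similarity flows.

Shooting from the sonic point, barrier arguments, and matching along a jump locus come from [L, JLS1, JLS2]. The new ingredients are coordinates in which nearly all the barriers are straight lines, and two monotonicity results, Lemmas 3.3 and 5.3.

## 2. Coordinates

Write $m=n-1$, $\varepsilon=1/\gamma$ and $\lambda=1+mk$.

Where $W>0$, system (1.2) has the entropy integral
$$
R^{q+1-\gamma}(C/x)^2W^q=\text{const},\qquad q=2mk/n>0 .
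$$
So $W$ cannot tend to $0$ at a point $x\neq0$. Also, $RW$ is continuous across jumps. Hence $W>0$ for every converging profile and every continuation. Set
$$
X=-\gamma V/W,\qquad E=1+\varepsilon X=1/W,\qquad v=C/W,\qquad y=v^2,
$$
and define the following polynomials in $X$:
$$
\begin{gathered}
P=kE(2+X)-X,\qquad g=mkE,\qquad A=nX-2g,\qquad B=2+n\varepsilon X+\varepsilon A,\\
H=(1+\varepsilon)A-B=n(1-\varepsilon)X-2-2g,\qquad K=1-mk+\varepsilon(n-mk)X .
\end{gathered}
$$
The first two equations of (1.2) give $\dot V+nV=-\varepsilon(WT+2mk)$. Substituting this shows that (1.2) is equivalent to
$$
\dot X=E(T-A),\qquad \dot y=y\big((1+\varepsilon)T-B\big),\qquad (y-1)T=mP, \tag{2.1}
$$
together with $\dot R/R=\varepsilon(T+2g)$. Off the sonic line $y=1$, this is a regular planar system. Along a $C^1$ solution, $T$ is continuous even where $y=1$.

Direct computation gives $A+mP=X(1+g)$, and then
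$$
(y-X)^{\displaystyle\cdot}=(\varepsilon T-B)(y-X)-KX, \tag{2.2}
$$
$$
\big(\log (y/E)\big)^{\displaystyle\cdot}=T-2-n\varepsilon X,\qquad \big(\log(y/E^{1+\gamma})\big)^{\displaystyle\cdot}=H. \tag{2.3}
$$

**Jumps.** Since $W>0$, particles move towards increasing $x$. By the standard jump relations for an ideal gas (see [JT, §3.1]), a nontrivial admissible jump has $y<1$ on the side of smaller $x$. The state on the other side is
$$
\hat E=\frac{(1+\varepsilon)E}{1-\varepsilon+2\varepsilon y},\qquad \hat y=\frac{2-(1-\varepsilon)y}{1-\varepsilon+2\varepsilon y}>1,\qquad \frac{\hat R}{\hat E}=\frac RE. \tag{2.4}
$$
These relations imply $(\hat y-\hat X)/\hat E=(y-X)/E$. The data (1.3) become
$$
X=y=X_1:=\frac2{1-\varepsilon}\quad\text{at }s=0,\qquad E_1:=E(X_1)=X_1-1=\tfrac12(1+\varepsilon)X_1 .
$$
At this point,
$$
\dot y=-2X_1E_1(n-2mk),\qquad H(X_1)=2m(1-kE_1). \tag{2.5}
$$

**Sonic points.** A $C^1$ solution can meet $y=1$ only at a root of $P$. For $a>0$ put $\beta=a/(2+a)$ and $E_a=1+\varepsilon a$. Then $P(a)=0$ exactly when
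$$
k=k(a):=\beta/E_a,\qquad\text{that is,}\qquad 1/k=1+2\varepsilon+2/a+\varepsilon a. \tag{2.6}
$$
In that case the other root is $2\gamma/a$, and
$$
mP=(X-a)Q,\qquad Q=mk(\varepsilon X-2/a).
$$
The value $H(a)$ is
$$
h(a):=n(1-\varepsilon)a-2-2m\beta=\frac{n(1-\varepsilon)a^2-2n\varepsilon a-4}{2+a}. \tag{2.7}
$$
The numerator is negative at $a=1$ and equals $4m$ at $a=X_1$. So $h$ has a single positive zero $\bar a$, and $1<\bar a<X_1$.

**Lemma 2.1.** *Let $0<a\le X_1$ and $k=k(a)$.*

1. *$k<1/2$. In particular, $A$ and $B$ are increasing, and $K>0$ for $X\ge0$.*
2. *$A\ge(1+m\beta)X$ for $X\ge a$, and $E_aQ(a)<A(a)$.*
3. *If $X>a$ and $y\ge E/E_a$, then $A-T>X$.*

*Proof.* Part 1 follows from (2.6) and $2/a\ge1-\varepsilon$.

The ratio $A/X$ is increasing for $X>0$ and equals $1+m\beta$ at $a$. Also $E_aQ(a)<m\beta a$. This proves part 2.

On the line $y=E/E_a$ we have $T=m\beta(X-2\gamma/a)$. Increasing $y$ moves $T$ towards $0$. So $T<m\beta X$ on and above the line, and part 3 follows. ∎

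Given a root $a$, put $\sigma=(y-1)/(X-a)$ and introduce a new time $\theta$ by $ds=(y-1)\,d\theta$. Then (2.1) becomes
$$
\begin{aligned}
dX/d\theta&=E(X-a)(Q-A\sigma),\\
d\sigma/d\theta&=\Psi(X,\sigma):=\big(1+\sigma(X-a)\big)\big((1+\varepsilon)Q-B\sigma\big)-\sigma E(Q-A\sigma).
\end{aligned}\tag{2.8}
$$
On a fixed line $y=1+\sigma(X-a)$ with $\sigma>0$, at points with $X\ne a$,
$$
(y-\sigma X)^{\displaystyle\cdot}=\Psi(X,\sigma)/\sigma. \tag{2.9}
$$
We need two evaluations of $\Psi$:
$$
\Psi(a,\sigma)=(E_a\sigma-1-\varepsilon)\big(A(a)\sigma-Q(a)\big)+h(a)\sigma, \tag{2.10}
$$
$$
\Psi(X,1/a)=-\frac X{a^2}\Big[1-mk\frac{2-a}a+\varepsilon(n-mka)X\Big]. \tag{2.11}
$$

## 3. The shooting problem

In this section $k=k(a)$.

**Lemma 3.1.** *Let $1\le a\le\bar a$. The quadratic $\Psi(a,\cdot)$ has exactly one root $\sigma_a\ge(1+\varepsilon)/E_a$. There is a unique solution curve $y=Y(X;a)$ of (2.1) through $(a,1)$ with slope $\sigma_a$. It extends to $X=X_1$ and is analytic in $(X,a,\varepsilon)$. Along it, $T$ is analytic and $\dot X<0$. Moreover $Y>E/E_a$ on $(a,X_1]$.*

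*Proof.* The quadratic (2.10) is convex. If $h(a)<0$, it is negative at $(1+\varepsilon)/E_a$. If $h(a)=0$, its roots are $(1+\varepsilon)/E_a$ and $Q(a)/A(a)<1/E_a$. In both cases $\sigma_a$ is the larger of two simple roots, and $A(a)\sigma_a>Q(a)$.

Thus $(a,\sigma_a)$ is a hyperbolic saddle of (2.8), and its unstable manifold lies in $X=a$. By the analytic stable manifold theorem, its stable manifold is an analytic graph $\sigma(X)$ depending analytically on the parameters. Every orbit off $X=a$ that tends to the saddle lies on this graph. This gives local existence and uniqueness of $Y$. Near $X=a$, the function $T=Q/\sigma$ is analytic and less than $A$.

For $X>a$ the curve solves
$$
E\,\frac{d\log y}{dX}=S:=1+\varepsilon-\frac H{A-T}. \tag{3.1}
$$
It starts above the line $y=E/E_a$. On that line, for $a<X\le X_1$,
$$
T-n\varepsilon X\le 2m\beta-\frac{2m\beta\gamma}a-\varepsilon a\le2m\beta-2\sqrt{2m\beta}<0 .
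$$
By (2.3) and Lemma 2.1(3), $y/E$ would be strictly increasing in $X$ at a first contact. So there is no contact. Hence $A-T>X$, the function $S$ stays bounded, and the curve extends to $X_1$. ∎

Define the shooting function
$$
F(a)=Y(X_1;a)-X_1,\qquad 1\le a\le\bar a .
$$
For $a=1$, divide (2.2) by $\dot X<0$. The result is a linear equation for $y-X$ with a positive source and zero value at $X=1$. Hence $F(1)>0$.

**Lemma 3.2.** *Let $\bar a\le a<X_1$, and let $\sigma_1=(X_1-1)/(X_1-a)$ be the slope of the chord from $(a,1)$ to $(X_1,X_1)$. A $C^1$ solution starting at $(X_1,X_1)$ has $\dot X<0$ and lies strictly above this chord for $s>0$, up to and including the first time that $X=a$. Moreover $F(\bar a)<0$.*

*Proof.* We first show that $\Psi(X,\sigma_1)>0$ on $[a,X_1]$. Since $\sigma_1>1$, this quadratic in $X$ has negative leading coefficient $\sigma_1\varepsilon(mk-n\sigma_1)$. It is positive at $X=a$ by (2.10). So it suffices to check $X=X_1$.

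By (2.2), (2.5) and (2.9), $\Psi(X_1,\sigma_1)=\sigma_1^2X_1J(k)$, where
$$
J(k)=2(a-1)(n-2mk)-(1-mk)-(n-mk)\delta,\qquad \delta=\frac2{\gamma-1}.
$$
The condition $h(a)\ge0$ reads
$$
\delta\le\frac{na^2-4}{na+2}. \tag{3.2}
$$
Regard $J$ as an affine function of $k$, with $a$ and $\delta$ fixed.

For $n=2$, (3.2) gives
$$
2J(\tfrac12)=4a-5-3\delta\ge\frac{a^2-a+1}{a+1}>0 .
$$
Also $J(0)=4a-5-2\delta>0$. Hence $J(k)>0$.

For $n=3$ we have $J(k)=2(a-1-\delta)+(1-2k)(4a-5-\delta)$. By (3.2),
$$
2J(\tfrac14)=8a-9-5\delta\ge\frac{(9a-2)(a-1)}{3a+2}>0,\qquad 3J(\tfrac13)=10a-11-7\delta\ge\frac{9a^2-13a+6}{3a+2}>0 .
$$

- Suppose $a\le2$. Then (3.2) gives $\delta\le a-1\le1$, so $J(\frac12)\ge0$ and $\varepsilon\le\frac13$. By (2.6), $1/k\le\frac53+\frac2a+\frac a3\le4$. So $k\in[\frac14,\frac12)$ and $J(k)>0$.
- Suppose $a>2$. Since $\delta<a$, the function $J$ is decreasing. If $\delta\le1$, then $J(k)>J(\frac12)>0$. If $\delta>1$, then $\varepsilon>\frac13$ and $1/k>\frac53+2\sqrt{2/3}>3$, so $J(k)>J(\frac13)>0$.

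This proves $\Psi(\cdot,\sigma_1)>0$.

Let $Z=y-1-\sigma_1(X-a)$. By (2.9), $\dot Z>0$ on the chord for $X>a$. By Lemma 2.1(3), $A-T>X$ on and above that part of the chord. So the solution has $Z>0$ and $\dot X<0$ while $X>a$. By continuity, $A-T\ge a$ when it first reaches $X=a$. If $Z=0$ at that time, then
$$
\dot Z=(\sigma_1E_a-1-\varepsilon)(A-T)+h(a)>0,
$$
which is impossible since $Z$ was positive just before.

Finally, for $a=\bar a$ we have $\sigma_a=(1+\varepsilon)/E_a<\sigma_1$. So $Y$ starts below the chord. At a first contact we would have $dZ/dX=\dot Z/\dot X<0$, which is impossible. Thus $F(\bar a)<0$. ∎

**Lemma 3.3.** *If $1<a<\bar a$ and $F(a)=0$, then $F'(a)<0$.*

*Proof.* We use a coordinate that fixes the sonic point:
$$
\xi=(X-a)/E_a,\qquad \zeta=1+\varepsilon\xi=E/E_a .
$$
Then $X=a\zeta+\xi$ and $kE=\beta\zeta$, and (3.1) reads $\zeta\,\partial_\xi\log y=S$. Moreover
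$$
T=\omega\phi,\qquad \omega=\frac{m\xi}{y-1}>0,\qquad \phi=\varepsilon\beta X-1+\beta .
$$
Put $\beta'=2/(2+a)^2<2/9$ and
$$
h'=n(1-\varepsilon)-2m\beta',\qquad \Lambda_0=n-2m\beta',\qquad \Lambda_1=\varepsilon+(1-2\varepsilon)\beta'\ge\varepsilon(1-\beta').
$$
At fixed $(\xi,y)$, the $a$-derivatives of $H$, $A$, $\phi$ are $\zeta h'$, $\zeta\Lambda_0$, $\zeta\Lambda_1$. Therefore
$$
\partial_aS=-\frac{\zeta\,\Gamma}{(A-T)^2},\qquad \Gamma=h'(A-\omega\phi)-H(\Lambda_0-\omega\Lambda_1).
$$
We claim that $\Gamma>0$ along $Y$ for $a\le X\le X_1$. At $X=a$, the quantity $\omega$ is defined by continuity.

We use two estimates. First, $E_a\le(1+\varepsilon)a$ gives
$$
kE_1\ge\frac{X_1}{2(2+a)}. \tag{3.3}
$$
Second, suppose $H(X)\le0$. Since $H$ is affine and $H(a)<0$, we have $S\ge1+\varepsilon$ on $[a,X]$. Hence at such a point
$$
y\ge\zeta^{1+\gamma}\ge1+(1+\varepsilon)\xi,\qquad \Lambda_0-\omega\Lambda_1\ge\Lambda_0-\frac{m\Lambda_1}{1+\varepsilon}=1+m\frac{1-3\beta'}{1+\varepsilon}>0 . \tag{3.4}
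$$

*Case 1: $h'\le0$.* Then $X_1\ge\frac n{2m}(2+a)^2\ge\frac34(2+a)^2$. By (3.3) and (2.5), $H(X_1)<0$. So (3.4) holds on all of $[a,X_1]$. Since $F(a)=0$, it gives $X_1\ge(E_1/E_a)^2$. Thus
$$
(1+a)^2>E_a^2>X_1-2\ge\tfrac34(2+a)^2-2,
$$
which forces $a>4$.

It follows that $X_1>27$, $\varepsilon a>3$, and $\varepsilon k>\frac3{4(2+a)}>2\beta'$. Hence
$$
-H>\big(2m\varepsilon k-n(1-\varepsilon)\big)X>2|h'|X .
$$
Since $\beta'<1/18$, (3.4) gives $\Lambda_0-\omega\Lambda_1>1+5m/12>n/2$. Since $\varepsilon aX>2$, we have $\phi>0$, so $A-T<nX$. These three bounds give $\Gamma>0$.

*Case 2: $h'>0$ and $H(X)\le0$.* Then $\Gamma>0$ by (3.4) and $A>T$.

*Case 3: $h'>0$ and $H(X)>0$.* Then $H(X_1)>0$, so (2.5) and (3.3) give $X-a<4+a$. Regard $\Gamma$ as an affine function of $\omega$. Its value at $\omega=0$ is
$$
h'A-H\Lambda_0=2\Lambda_0+2mn\varepsilon\Big[\beta^2-\frac{2-\varepsilon a^2}{(2+a)^2E_a}(X-a)\Big].
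$$
We have
$$
\frac{\varepsilon(2-\varepsilon a^2)}{E_a}\le\frac{\varepsilon(2-\varepsilon)}{1+\varepsilon}<\frac35,\qquad \frac{4+a}{(2+a)^2}<\frac59 .
$$
So the value at $\omega=0$ exceeds $2(n-\frac{4m}9-\frac{mn}3)$, which is positive for $n=2,3$.

If $\phi\le0$, then $\Gamma$ increases with $\omega$, and we are done. If $\phi>0$, then $0<\omega<A/\phi$. At $\omega=A/\phi$ the value of $\Gamma$ is $H(A\Lambda_1-\Lambda_0\phi)/\phi$. This is positive because
$$
A\ge n\beta X,\qquad \Lambda_1\ge\varepsilon(1-\beta'),\qquad 0<\Lambda_0\le n(1-\beta'),\qquad \phi<\varepsilon\beta X .
$$
The claim follows.

Now let $w(\xi)=\frac{d}{da}\log Y(a+E_a\xi;a)$. This function is analytic, $w(0)=0$, and
$$
\zeta w'=\frac{yHT}{(y-1)(A-T)^2}\,w+\partial_aS .
$$
Letting $\xi\downarrow0$ gives $(1-\mu)w'(0)=\partial_aS<0$, where
$$
\mu=\frac{-H/(A-T)}S\cdot\frac{-T}{A-T}\,\bigg|_{X=a}.
$$
The first factor lies in $(0,1)$ and the second is less than $1$. So $\mu<1$ and $w'(0)<0$. At any later zero of $w$ we would have $w'<0$. Hence $w<0$ for $\xi>0$.

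Finally, $\xi_1(a)=(X_1-a)/E_a$ is decreasing in $a$, and $S>0$ at $(X_1,X_1)$ by (2.5). Therefore
$$
F'(a)/X_1=w(\xi_1)+\xi_1'(a)\,S/\zeta<0. \qquad∎
$$

We conclude that $F$ has exactly one zero $a_*\in(1,\bar a)$, with
$$
F>0\ \text{ on }[1,a_*),\qquad F<0\ \text{ on }(a_*,\bar a]. \tag{3.5}
$$
Set $k_*=k(a_*)$ and $\lambda_*=1+mk_*$. Lemma 2.1 gives $\lambda_*<(n+1)/2$. The implicit function theorem shows that $\lambda_*$ is analytic in $\gamma$.

## 4. The converging flow: proof of (a) and (b)

### Existence

Take $a=a_*$. The curve $Y$ gives an analytic solution that starts at $(X_1,X_1)$ and crosses $(a,1)$ at a finite $s$. Since $\sigma_a>(1+\varepsilon)/E_a>1/a$, it then enters the triangle
$$
\Delta=\{0<y<X/a,\ X<a\}.
$$
From $h(a)<0$ we get $(1-\varepsilon)a^2-2\varepsilon a<2$, which implies $ka<1$. So the bracket in (2.11) is positive. By (2.9), the solution cannot leave $\Delta$ through $y=X/a$. The line $y=0$ is invariant.

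The function $(1-y)(A-T-X)=(1-y)(A-X)+mP$ is affine in $y$. It equals $gX$ at $y=0$ and $(1-y)mX/E_a$ at $y=X/a$. Hence $\dot X<-X$ in $\Delta$. The solution therefore stays in $\Delta$ and tends to the origin as $s\to\infty$, that is, as $x\uparrow0$. Since $X$ decreases throughout, $V$ increases.

Near the origin, $\mathbf z=(X,v)$ satisfies
$$
x\,d\mathbf z/dx=\mathbf z+\mathbf N(\mathbf z),
$$
where $\mathbf N$ is analytic, $\mathbf N=O(|\mathbf z|^2)$, and the second component of $\mathbf N$ is divisible by $v$. Since $\mathbf z\to0$, we have $\mathbf z=O(|x|^{3/4})$. The vector $\mathbf w=\mathbf z/x$ solves
$$
d\mathbf w/dx=x^{-2}\mathbf N(x\mathbf w). \tag{4.1}
$$
Along the solution the right side is $O(|x|^{-1/2})$, so $\mathbf w$ has a limit at $0$. The right side of (4.1) is analytic in $(x,\mathbf w)$. Hence $\mathbf w$ extends uniquely and analytically across $x=0$. So does $\log R$, because $T+2g$ vanishes at $\mathbf z=0$.

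The component $v/x$ solves a homogeneous linear equation with an analytic coefficient. So it does not vanish at $0$, and $L<0$.

Clearly $\ell\ge0$. If $\ell=0$, then $X=\kappa y+O(|x|^3)$, and $\kappa\ge a>1$ because the solution lies in $\Delta$. But then $\dot X=-\lambda X-2mky+O(|x|^3)$ and $\dot y=-2\lambda y+O(|x|^3)$. These force $\kappa=2mk/\lambda<1$, a contradiction. So $\ell>0$, and (P2) holds.

### Uniqueness

Take any converging profile, with any exponent. Let $s_*$ be the first time that $y=1$, and put $a=X(s_*)$, so that $P(a)=0$. Assume that
$$
X\text{ is nonnegative and nonincreasing on }[0,s_*]. \tag{4.2}
$$
This holds for monotone profiles. We show that (4.2) forces the profile to be the one just constructed.

Since $P(0)>0$, we have $0<a\le X_1$. If $a=X_1$, then $\dot X(0)=-E_1A(X_1)<0$, which contradicts (4.2). By (2.2), $y<X$ on $(0,s_*]$, so $a>1$. Lemma 3.2 excludes $a\ge\bar a$, since the solution would pass $X=a$ with $y>1$ and $\dot X<0$. Thus $1<a<\bar a$.

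At $s_*$ we have $T\le A$, so $\dot y=(1+\varepsilon)(T-A)+h(a)<0$. Taking difference quotients in $(y-1)T=(X-a)Q$ gives $\dot yT=\dot XQ$. If $\dot X=0$, this yields $T=0$, whereas $T=A>0$. Hence $\dot X<0$.

The slope $\sigma=\dot y/\dot X$ exceeds $(1+\varepsilon)/E_a$ by (3.1). Since $T=Q/\sigma$, it is a root of $\Psi(a,\cdot)$. So $\sigma=\sigma_a$, and by Lemma 3.1 the profile follows $Y(\cdot\,;a)$ on both sides of $s_*$. Thus $F(a)=0$ and $a=a_*$. Uniqueness for the regular system off $y=1$ identifies the whole profile. This proves (a).

### Minimality

Consider any converging profile with $0<k\le k_*$. Then $P(a_*)\le0$, so $P$ has roots $0<a_-\le a_*\le a_+$. It suffices to verify (4.2).

Suppose first that $a_+<X_1$. If $a_+\le\bar a$, then $F(a_+)\le0$ by (3.5). So the solution stays on or above $Y(\cdot\,;a_+)$ while $X>a_+$, and $\dot X<0$ there by Lemma 2.1(3). If $a_+>\bar a$, Lemma 3.2 gives $\dot X<0$ while $X>a_+$.

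In the region $a_-\le X\le a_+$, $y>1$, we have $T\le0<A$. So again $\dot X<0$.

It remains to exclude reaching $X=a_-$ with $y>1$. By (2.2), $y\le X$, so this would require $a_->1$. But then $F(a_-)\ge0$, and the solution stays on or below $Y(\cdot\,;a_-)$, which equals $1$ at $a_-$. This proves (4.2), and hence (b).

## 5. The reflected shock: proof of (c)

Fix $k=k_*$. Let $a_-\le a_+$ be the roots of $P$; one of them is $a_*$. Let $X_0\in(0,a_-)$ be the zero of $A$. Since $H$ is affine and is negative at $-\gamma$ and at $a_*$,
$$
H<0\quad\text{on }[-\gamma,a_-]. \tag{5.1}
$$
For $x>0$ we also use $\tau=-s$, which increases with $x$.

**Lemma 5.1 (inner curve).** *Exactly one orbit of (2.1) tends to $(X_0,\infty)$ as $\tau\to\infty$. In $\{y>1\}$ it is the graph $X=b(y)$ of a strictly decreasing function on $(1,\infty)$, with $b(1+)=a_-$.*

*Proof.* In the variables $(X,1/y)$ and time $\tau$, the point $(X_0,0)$ is a saddle with eigenvalues $EA'>0$ and $-B<0$. Its stable manifold satisfies
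$$
X-X_0\sim\frac{mEP}{EA'+B}\Big|_{X_0}\cdot\frac1y .
$$
So for large $y$ the orbit has $X>X_0$ and $\dot X>0>\dot y$. That is, it lies in the region
$$
X_0<X<a_-,\qquad \frac{(1+\varepsilon)mP}B<y-1<\frac{mP}A .
$$
Both boundary graphs are strictly decreasing. On the upper one, $\dot X=0$ and $\dot y=yH<0$. On the lower one, $\dot y=0$ and $\dot X=-EH/(1+\varepsilon)>0$. So the orbit stays in the region as $s$ increases, and it converges monotonically. By (5.1), the closure of the region has no rest point with $y>1$. The limit is therefore $(a_-,1)$. ∎

Let $(0,x_s)$ be the maximal interval on which the solution continued by (4.1) exists with $E>0$ and $0<y<1$. We call this part of the solution the *outer curve*.

**Lemma 5.2 (outer curve).** *On the outer curve, $X<y$ and $y$ is strictly increasing. Moreover $x_s<\infty$, and $(X,y)\to(X_s,1)$ as $x\uparrow x_s$, where $-\gamma<X_s<a_-$.*

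*Proof.* By (P2), $X<0$ for small $x>0$. At a point with $X=y>0$, (2.2) gives $d(y-X)/d\tau>0$. Hence $X<y$ throughout.

**Step 1: $X<a_-$.** There are three cases.

*Case A: $a_->1$.* This follows from $X<y<1$.

*Case B: $a_-\le1$ and $mk(2-a_-)<a_-$.* Apply (2.9) and (2.11) to the root $a_-$. They give $\frac d{d\tau}(y-X/a_-)>0$ on the segment $y=X/a_-$, $0<y<1$. So $X<a_-y$.

*Case C: $a_-\le1$ and $mk(2-a_-)\ge a_-$.* We show that $X<0$ by carrying a barrier for the Mach number through $x=0$. A bound on the Mach number at collapse is used for a similar purpose, for different flows, in [CCSV].

Here $a_*=2\gamma/a_-<X_1$, so $\gamma-1<a_-$ and $\varepsilon>\frac12$. The case hypothesis reads
$$
m(2-a_-)\ge(2+a_-)(1+\varepsilon a_-),
$$
which forces $m=2$ and $a_-<\frac12$. With (2.6) we obtain
$$
\gamma<\tfrac32,\qquad \varepsilon a_*>4,\qquad k<\tfrac16,\qquad g<E/3 .
$$
The function $Z=\varepsilon X/v-1-v$ is analytic across $x=0$. At the last $x<0$ where $v=\frac13$, the solution is in $\Delta$. There $\varepsilon X/v>\varepsilon a_*v>\frac43$, so $Z>0$. From then until $x_s$ we have $-1<v<\frac13$.

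At a zero of $Z$ we have $\varepsilon X=v+v^2$. Substituting into (2.1), with $j=1+2v\in(-1,\frac53)$, gives
$$
\frac{dZ}{dx}=\frac{-v/x}{2\lambda(1-y)}\,\mathcal N,
$$
$$
\mathcal N=2(1-v^2)(1+3\varepsilon X-g)-(\gamma-1)(2-g)(1+v)j+2(1-\varepsilon)g(2+v).
$$
The factor $-v/x$ is positive, including at $x=0$. Also $E=(3+j^2)/4$, so $1+3\varepsilon X-g>\frac23j^2$. Hence $\mathcal N>0$ if $j\le0$.

If $j>0$, use $1-\varepsilon\ge\frac23(\gamma-1)$ and $2+v\ge\frac32(1-v^2)$ to get
$$
\frac{\mathcal N}{1+v}\ge2(1-v)(1+3\varepsilon X-g)+2(\gamma-1)\big(g(1-v)-j\big).
$$
With $v$ and $g$ fixed, the right side is affine in $\gamma-1\in[0,\frac12]$. It is positive at $0$. At $\frac12$ it is at least
$$
\tfrac1{24}(3-j)(3+17j^2)-j .
$$
This is positive, since $3+17j^2\ge14j$ on $(0,1]$ and $3+17j^2\ge20j$ on $[1,\frac53]$.

So $dZ/dx>0$ at every zero, and $Z$ stays positive. For $x>0$ we have $-1<v<0$, so $Z>0$ implies $X<0$.

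**Step 2: the curve reaches $y=1$.** By Step 1, $P>0$, so $-T\ge mP$. Thus
$$
\frac{d\log y}{d\tau}=D:=B-(1+\varepsilon)T\ge N:=B+(1+\varepsilon)mP .
$$
We have
$$
N=(1+\varepsilon)X(1+g)-H=2E(1+g)-(1-\varepsilon)X(m-g).
$$
The first expression is positive on $[0,a_-]$ and the second on $[-\gamma,0]$. So $D$ has a positive lower bound. Hence $y$ increases and $x_s<\infty$. Furthermore,
$$
\frac{d\log E}{d\log y}=\varepsilon\frac{A-T}D=\frac\varepsilon{1+\varepsilon}\Big(1+\frac HD\Big) \tag{5.2}
$$
is bounded. So $X$ has a limit $X_s\in(-\gamma,a_-]$, and $y\to1$ by maximality.

**Step 3: $X_s<a_-$.** This is clear in Cases A and C.

In Case B, $\sigma=(y-1)/(X-a_-)$ lies in $(0,1/a_-)$. The convex quadratic $\Psi(a_-,\cdot)$ is negative at $0$, because $Q(a_-)<0$. It is negative at $1/a_-$ by (2.11). If $X_s=a_-$, then $d\sigma/d\theta$ is eventually bounded away from zero. But $(a_-,1)$ is a rest point of (2.1) in the time $\theta$, so reaching it takes infinite $\theta$-time. This contradicts the boundedness of $\sigma$. ∎

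**Lemma 5.3 (jump locus).** *Along the outer curve, the quantities $\hat X$ and $\hat y$ given by (2.4) are strictly decreasing in $x$.*

*Proof.* For $\hat y$ this follows from (2.4), since $y$ increases. By (5.2), $d\hat E/dy<0$ is equivalent to
$$
(A-T)(1-\varepsilon+2\varepsilon y)<2yD .
$$
This is clear if $A\le T$, so assume $A>T$. Since $D=(1+\varepsilon)(A-T)-H$, we must show
$$
(A-T)(1-\varepsilon-2y)<-2yH .
$$
Using $X<y$,
$$
(1-y)(A-T)=X(1+g)-Ay<y(1+3g-nX).
$$
Also $1-\varepsilon-2y\le(1-\varepsilon)(1-y)$. Therefore
$$
(A-T)(1-\varepsilon-2y)<y\big(1+3g-n(1-\varepsilon)X\big)=-2yH-y\big(3+g-n(1-\varepsilon)X\big).
$$
The last bracket is positive because $X<1$ and $n\le3$. ∎

### Existence of the continuation

By Lemmas 5.1–5.3, $\hat X-b(\hat y)$ is continuous and strictly decreasing on $(0,x_s)$. Its limits at the two ends are $X_1-b(X_1)>0$ and $X_s-a_-<0$. So it has exactly one zero $x_H$.

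Follow the outer curve up to $x_H$, jump by (2.4), and follow the inner curve for all $x>x_H$. Take $v=-\sqrt y$ and obtain $R$ by integration. The shock is admissible and has positive strength, because $y(x_H-)<1$.

Property (P1) holds because $E$ ranges over a compact subset of $(0,\infty)$. Property (P3) holds because $y\to\infty$ and $X\to X_0$, and $A=0$ means $nV=-2m\varepsilon k$.

### Uniqueness of the continuation

Take any continuation. By (4.1), it agrees with the outer curve until its first jump or until $x_s$. Off the finite exceptional set,
$$
\frac d{d\tau}(y-1)^2=2y\big(B(y-1)-(1+\varepsilon)mP\big). \tag{5.3}
$$
So a solution cannot be continued continuously past a sonic point with $P>0$. It also cannot arrive continuously at a sonic point with $P<0$. No admissible jump starts from $y\ge1$.

Since $P(X_s)>0$, the first jump must therefore occur in $(0,x_s)$. Jumps preserve the sign of $y-X$, so it lands in
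$$
\Omega=\{y>1,\ y>X\}.
$$

*The solution stays in $\Omega$ and has no further jump.* While $y>1$ there is no jump, and (2.2) preserves $y>X$. Suppose the solution reaches $y=1$. Then $X\le1<a_+$ there, and (5.3) forces $X=a_-$. In the time $\theta$, the linearization of (2.1) at $(a_-,1)$ has trace $EQ-B<0$ and determinant $EQH>0$. So this point is a sink. In $\Omega$, $\theta$ decreases as $x$ increases, so the sink cannot be approached.

Thus the solution remains in $\Omega$ for all later $\tau$.

*It never has $X\le X_0$.* In that region $A\le0<T$. So $X$ would decrease strictly, and $d\log E/d\tau<\varepsilon A$ would give $E\to0$. Then $B\to-2m$, and $d\log y/d\tau<B$ would contradict $y>1$.

*It never has $X\ge a_-$.* We have $P=\varepsilon k(X-a_-)(X-a_+)$ and $y-1>\max(0,X-a_+)$. So $T\le m\varepsilon k(X-a_-)$ in that region, and
$$
dX/d\tau\ge E\big[A(a_-)+(n-3m\varepsilon k)(X-a_-)\big].
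$$
Here $A(a_-)>0$ and $n-3m\varepsilon k>0$. So $X$ would blow up at a finite $\tau$, contradicting $W>0$.

Hence $X_0<X<a_-$ after the jump. By (2.3) and (5.1), $y\to\infty$, so $T\to0$. Then $X\to X_0$, since otherwise $dX/d\tau=E(A-T)$ would drive $X$ to $a_-$. By Lemma 5.1, the solution lies on the inner curve. The jump is therefore at $x_H$, and the continuation is the one constructed above. This proves (c).

## 6. The weak formulation: proof of (d)

All hypotheses of the theorem of [JT] have now been verified. We give a short direct proof that also yields the entropy inequality. As in [JT], the point is that the flux through small spheres tends to zero.

Put $d=r+|t|^{1/\lambda}$. We claim that
$$
\rho\lesssim1,\qquad |u|\lesssim d^{1-\lambda},\qquad p\lesssim d^{2-2\lambda}. \tag{6.1}
$$
For $x<-1$ this is trivial. For $-1\le x\le x_H$, we have $d\lesssim r$, and $R$, $V/x$, $C/x$ are bounded. For $x>x_H$, we have $d\lesssim t^{1/\lambda}$ and $|u|\lesssim r/t$. In this last region $T>0$ and $\dot R>0$. So at fixed $t$, both $p$ and $\rho$ increase with $r$ and are bounded by their values just behind the shock. This proves (6.1).

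The conserved densities are thus $O(1+r^{2-2\lambda})$, uniformly in $t$. This bound is locally integrable, since $2\lambda-2<m$. At each time, the densities are continuous in $t$ at almost every point of space. Dominated convergence gives continuity in $L^1_{\rm loc}$.

All fluxes, including $\rho\mathbf u\,\chi(p\rho^{-\gamma})$, are bounded by a constant times
$$
1+d^{3-3\lambda}\le1+r^{2-2\lambda}|t|^{1/\lambda-1}, \tag{6.2}
$$
which is locally integrable in space-time.

In $\{r>0\}$ the flow is a piecewise smooth solution whose jumps satisfy the Rankine–Hugoniot conditions. The quantity $p\rho^{-\gamma}$ is constant along particle paths in smooth regions and increases across both shocks. So (1.1) and the entropy inequality hold in distributions on $\{r>0\}$.

Given a test function on $\mathbb R\times\mathbb R^n$, multiply it by $\eta(r/\delta)$. Here $\eta$ is smooth, $0\le\eta\le1$, $\eta=0$ on $[0,1]$, and $\eta=1$ on $[2,\infty)$. By (6.2), the term containing the gradient of the cutoff is
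$$
O\big(\delta^m+\delta^{m+2-2\lambda}\big)=O\big(\delta^{m(1-2k_*)}\big).
$$
It tends to zero with $\delta$, because $k_*<\frac12$. The remaining terms converge by dominated convergence. This proves (d) and completes the proof of the Theorem. ∎
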